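\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{introconj}[introthm]{Conjecture}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{assumption}[equation]{Assumption}
\newtheorem{example}[equation]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\wW}{\widetilde W}
\newcommand{\wY}{\widetilde Y}
\newcommand{\ud}{\underline d}
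\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\covol}{covol}

\title{Knots in fibered three-manifolds are determined by their complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the oriented knot complement conjecture and the cosmetic surgery conjecture for all knots in all closed oriented three-manifolds that fiber over the circle. The proof uses Heegaard Floer correction terms in finite covers to show that a knot with a purely cosmetic surgery must be nullhomotopic.
\end{abstract}

\maketitle

\section{Introduction}

Gordon and Luecke \cite{GL} proved that a knot in $S^3$ can be recovered from its complement. The same is expected in every three-manifold, as long as orientations are respected \cite[Conjecture 6.2]{Gor}, \cite[Problem 1.81(D)]{Kir}.

\begin{introconj}\label{conj:complement}
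Let $K$ be a knot in a closed oriented three-manifold $Y$, whose exterior is irreducible and is not a solid torus. If a knot $K'\subset Y$ has the same oriented exterior, then an orientation-preserving homeomorphism of $Y$ carries $K$ to $K'$.
\end{introconj}

This would follow from the \emph{cosmetic surgery conjecture} \cite[Conjecture 6.1]{Gor}, \cite[Conjecture 1.2]{FPS}. Here and below, $\cong$ denotes orientation-preserving homeomorphism.

\begin{introconj}\label{conj:cosmetic}
Let $M$ be a compact oriented three-manifold whose boundary is an incompressible torus. If $r\neq r'$ are slopes on $\partial M$, then $M(r)\not\cong M(r')$.
\end{introconj}

Conjecture~\ref{conj:complement} is known for nullhomologous knots in L-spaces \cite{Gai}, for knots in circle bundles over surfaces of genus at least two \cite{CY}, and, by recent work of Lee \cite{Lee}, for knots in elliptic manifolds. A proof of Conjecture~\ref{conj:cosmetic} for exteriors of knots in $S^3$ has been announced in \cite{OAI}, following \cite{NW,Han,DLME}. It has also been checked for the one-cusped census manifolds \cite{FPS}. For an arbitrary ambient manifold, Daemi, Manolescu and Rozenblyum settled the case of one homotopy class. We call a knot \emph{trivial} if it bounds an embedded disk.

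\begin{introthm}[{\cite[Theorem 3]{DMR}}]\label{thm:DMR}
If a nullhomotopic knot in a closed oriented three-manifold $Y$ has a non-trivial surgery $Y'$ with $Y'\cong Y$, then the knot is trivial.
\end{introthm}

For $b_1(Y)>0$ this goes back to Lackenby \cite{Lac}. Our main result removes the hypothesis on the homotopy class when $Y$ is fibered.

\begin{introthm}\label{thm:main}
Let $Y$ be a closed oriented three-manifold that fibers over the circle, or a connected sum of such manifolds. If a knot in $Y$ has a non-trivial surgery $Y'$ with $Y'\cong Y$, then the knot is trivial.
\end{introthm}

There is no restriction on the knot, the slope, the genus of the fiber, the monodromy or the first Betti number. Thus Conjecture~\ref{conj:cosmetic} holds for every pair of slopes such that one of the two fillings is fibered. Conjecture~\ref{conj:complement} follows, without its hypotheses on the exterior.

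\begin{introthm}\label{thm:complement}
Let $Y$ be as in Theorem~\ref{thm:main}. If two knots in $Y$ have orientation-preservingly homeomorphic exteriors, then an orientation-preserving homeomorphism of $Y$ carries one to the other.
\end{introthm}

Knots that lie on a fiber give the following special case.

\begin{introcor}\label{cor:twist}
Let $\psi$ be a mapping class of a closed oriented surface, and let $T_c$ be the Dehn twist along an essential simple closed curve. The mapping tori of $T_c^n\psi$, $n\in\Z$, are pairwise distinct as oriented manifolds.
\end{introcor}

In particular, a non-zero power of a Dehn twist is never a commutator. Statements of this kind are usually proved with Lefschetz fibrations \cite{KO,EK}.

These results come from an obstruction that applies to every three-manifold. Put $\pi=\pi_1(Y)$ and $G=H_1(Y;\Z)/\Tors$. For $N\geq 1$ let
\[
G_N=G/NG,\qquad \pi_N=\ker(\pi\to G_N).
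\]
Let $p$ be a prime, and let $\gamma\in\pi$ be rationally nullhomologous, so that $\gamma$ lies in every $\pi_N$. We say that $\gamma$ is \emph{$p$-visible} if, for some $N$, it has non-trivial image under a homomorphism from $\pi_N$ to a finite $p$-group. The same is then true for every multiple of $N$.

\begin{introthm}\label{thm:invisible}
Let $K$ be a knot in a closed oriented three-manifold $Y$, representing $\kappa\in\pi_1(Y)$. Suppose that surgery along a slope at distance $\Delta\geq1$ from the meridian gives $Y'\cong Y$. Then $K$ is rationally nullhomologous, and the following hold.
\begin{enumerate}
\item[(a)] If $\Delta=1$, there is no prime $p$ for which $\kappa$ is $p$-visible.
\item[(b)] If $\Delta>1$, there is a prime $p$ dividing $\Delta$ for which $\kappa^\Delta$ is not $p$-visible.
\end{enumerate}
\end{introthm}

When $Y$ is fibered, every non-trivial rationally nullhomologous element is $p$-visible for every $p$. So Theorem~\ref{thm:invisible} reduces Theorem~\ref{thm:main} to Theorem~\ref{thm:DMR}. We do not prove Conjectures~\ref{conj:complement} and~\ref{conj:cosmetic} in general. For instance, Theorem~\ref{thm:invisible} says nothing about integer homology spheres.

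\subsection{Sketch of the proof}
Assume first that $\Delta=1$, and let $W$ be the trace of the surgery. As in the index computation of \cite{DMR}, we glue copies of $W$ end to end to form closed four-manifolds. The signature is multiplicative under covers. It follows that every finite cover of $W$ compatible with the homeomorphism $Y'\cong Y$ is definite, say negative definite.

Lee \cite{Lee} showed, by summing correction terms over all spin$^c$ structures, that a non-zero isotropic homology class in a rational homology sphere obstructs cosmetic surgery. We run his argument in a finite regular cover, summing only over the spin$^c$ structures that are invariant under the deck group. This shows that if $\kappa$ dies in a finite $p$-quotient, then it dies in the next stage of the $p$-central series. By induction it dies in all finite $p$-quotients.

That is not enough, since a fibered manifold can have very few $p$-quotients. We must start the induction in the cover $Y_N$ corresponding to $\pi_N$. To do so, we need the linking matrix of the lifts of $K$ to $Y_N$ to be standard. This is the main step of the paper.

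By Elkies' theorem, the definite part of the intersection form of each closed-up cover is diagonal. (Diagonalization is applied to finite covers in a similar spirit in \cite{FHMT}, and the action of deck groups on definite forms is studied in \cite{HR}.) Because there is only one handle, the diagonal basis is a single free orbit of the deck group. We write a fixed cycle of the free abelian cover of $W$ in these bases. The coefficients stay bounded, so they assemble into an element of the ordinary group ring of a torsion-free profinite group. This ring has no zero divisors. From this and an integrality estimate we deduce that each basis vector is supported in a single copy of the cobordism, which is what we need.

For $\Delta>1$ the cobordism is an orbifold with one singular point. We first pass to a cover that is a manifold, and a computation with Dedekind sums shows that this cover is again definite. The rest of the argument is unchanged.

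\subsection{Organization of the paper}
Section~\ref{sec:covers} constructs the covers and proves that they are definite. Section~\ref{sec:correction} collects the consequences of the correction term inequality. Section~\ref{sec:abelian} carries out the main step, and Section~\ref{sec:proofs} proves the results stated above. Section~\ref{sec:examples} gives two examples showing where the hypotheses are used.

\section{Finite covers of the surgery cobordism}\label{sec:covers}

Until the end of the proof of Theorem~\ref{thm:invisible} we keep its notation. Let $M$ be the exterior of $K$, let $r$ be the meridian, and let $r'$ be the surgery slope. Fix an orientation-preserving diffeomorphism
\[
\phi\colon Y'=M(r')\longrightarrow Y=M(r)
\]
that preserves a basepoint on $\partial M$. Write $\pi'=\pi_1(Y')$. Homology has integer coefficients unless stated otherwise.

\subsection{The cobordism}

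\begin{lemma}\label{lem:homology}
The knot $K$ is rationally nullhomologous. The groups $H_1(Y)/\Tors$ and $H_1(Y')/\Tors$ are the same quotient $G$ of $H_1(M)$. The slopes can be oriented so that $r'-r$ is torsion in $H_1(M)$.
\end{lemma}

\begin{proof}
The image of $H_1(\partial M;\Q)$ in $H_1(M;\Q)$ is a line. Filling along the rational longitude preserves $b_1$, and every other filling kills this line. Since $b_1(Y)=b_1(Y')$ and $r\neq r'$, both fillings kill it. This gives the first two claims.

For $s=r,r'$, the order of $\Tors H_1(M(s))$ is $|\Tors H_1(M)|$ times the divisibility of $s$ in $H_1(M)/\Tors$. So $r$ and $r'$ have equal divisibility. They lie on one line, and hence agree up to sign modulo torsion.
\end{proof}

Let $S$ and $S'$ be the two filling solid tori. The boundary of
\[
(M\times[0,3])\cup (S\times[0,1])\cup (S'\times[2,3])
\]
consists of $-Y$, $Y'$ and a lens space of order $\Delta$. Coning off the lens space gives an orbifold cobordism $W$ from $Y$ to $Y'$. For $\Delta=1$ this is the trace of the surgery.

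A $2$-chain in $M$ bounded by copies of $r$ and $r'$ can be capped with meridian disks of $S$ and $S'$ to give a $2$-cycle in $W$. If $o(r'-r)=0$ in $H_1(M)$ with $o>0$, the resulting cycle has self-intersection $\pm o^2\Delta$. Together with $H_2(Y;\Q)$ it spans $H_2(W;\Q)$. After reversing the orientation of $M$ if necessary, we assume that the sign is negative. Thus $\sigma(W)=-1$, and the non-degenerate part of the rational intersection form is $\langle-\Delta\rangle$.

The cone point is modeled, with its orientation, on the quotient of $\C^2$ by $\Z/\Delta$ acting with weights $(1,q)$, for some $q$ prime to $\Delta$. Let $X$ be the closed orbifold obtained by gluing the two ends of $W$ by $\phi$.

\subsection{Matched subgroups}
The orbifold fundamental group of $W$ is
\[
\bar\pi=\pi_1(M)/\langle\!\langle r,r'\rangle\!\rangle=\pi/\langle\!\langle\kappa^\Delta\rangle\!\rangle .
\]
It is a quotient of both $\pi$ and $\pi'$. For a normal subgroup $U\subset\pi$ containing $\kappa^\Delta$, let $U'\subset\pi'$ be the preimage of the image of $U$ in $\bar\pi$. Then $\pi/U=\pi'/U'$.

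\begin{definition}
A normal subgroup $U\subset\pi$ of finite index is \emph{matched} if $\kappa^\Delta\in U$ and $\phi_*(U')=U$. It is \emph{unwrapped} if it is matched and $\kappa$ has order exactly $\Delta$ in $\pi/U$.
\end{definition}

By Lemma~\ref{lem:homology}, every $\pi_N$ is matched. An intersection of two matched subgroups is matched.

\begin{lemma}\label{lem:next}
Let $U\subset\pi_N$ be matched, let $p$ be a prime, and put $U_+=[\pi_N,U]\,U^p$. If $\kappa^\Delta\in U_+$, then $U_+$ is matched.
\end{lemma}

\begin{proof}
The subgroup $U_+$ is normal and of finite index in $\pi$. We have $\phi_*^{-1}(U_+)=[\pi_N',U'](U')^p$, and this group has the same image in $\bar\pi$ as $U_+$. It is therefore contained in $(U_+)'$. Both subgroups have index $[\pi:U_+]$ in $\pi'$, so they are equal.
\end{proof}

The following assumption is in force from now on. It is vacuous for $\Delta=1$.

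\begin{assumption}\label{ass}
The element $\kappa^\Delta$ is $p$-visible for every prime $p$ dividing $\Delta$.
\end{assumption}

\begin{lemma}\label{lem:unwrap}
There are an integer $N_0$ and unwrapped subgroups $U_N\subset\pi_N$, indexed by the multiples $N$ of $N_0$, with the following properties. If $N$ divides $N'$, then $U_{N'}=U_N\cap\pi_{N'}$, and the inclusion induces an isomorphism $\pi_{N'}/U_{N'}\to\pi_N/U_N$. Every prime dividing the order of the group
\[
P=\pi_N/U_N
\]
divides $\Delta$.
\end{lemma}

\begin{proof}
Choose $N_1$ so that $\kappa^\Delta$ survives in a finite $p$-quotient of $\pi_{N_1}$ for each $p\mid\Delta$. Fix such a prime. Starting from $\pi_{N_1}$, iterate the operation $U\mapsto[\pi_{N_1},U]U^p$. This produces the lower $p$-central series of $\pi_{N_1}$.

The order of $\kappa$ in the successive quotients is a power of $p$. It grows by a factor of at most $p$ at each step, and eventually it does not divide $\Delta$. So at some stage it equals the $p$-part of $\Delta$. That stage is matched, by repeated use of Lemma~\ref{lem:next}.

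Let $U^0$ be the intersection of these subgroups over all $p\mid\Delta$, with $U^0=\pi_{N_1}$ if $\Delta=1$. For $N_1\mid N$ put $U_N=U^0\cap\pi_N$. This subgroup is unwrapped. The group $\pi_N/U_N$ is the image of $\pi_N$ in the finite group $\pi_{N_1}/U^0$. Choose $N_0$ to make this image as small as possible.
\end{proof}

Let $U$ be unwrapped, and write
\[
D=\pi/U,\qquad \delta=|D|/\Delta .
\]
Denote the associated covers by $M_U$, $Y_U$, $Y_U'$ and $W_U$. The manifold $M_U$ has $\delta$ boundary tori, and on each of them the lifts of $r$ and $r'$ form a basis. Hence $W_U$ is a smooth manifold. It is obtained from $Y_U\times[0,1]$ by attaching $2$-handles along the $\delta$ components of the preimage of $K$. We call these components the \emph{lifts} of $K$. The group $D$ acts freely on $W_U$ away from the centers of the handles, whose stabilizers are the conjugates of $\langle\kappa\rangle$.

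The map $\phi$ induces an automorphism $\alpha$ of $D$. It lifts to a diffeomorphism $\phi_U\colon Y_U'\to Y_U$ with $\phi_U\circ g=\alpha(g)\circ\phi_U$. Let $X_{U,n}$ be the closed manifold obtained by gluing $n$ copies of $W_U$ cyclically by $\phi_U$. We call these copies \emph{blocks}, and index them by $\Z/n$. If $\alpha^n=1$, then $D\rtimes\Z/n$ acts on $X_{U,n}$ with quotient $X$. Here $\Z/n$ shifts the blocks, and $g\in D$ acts on the $j$th block by $\alpha^j(g)$.

\subsection{The covers are definite}

\begin{prop}\label{prop:definite}
The integer $\Delta$ is odd, and $\sigma(W_U)=-\delta$ for every unwrapped $U$.
\end{prop}

\begin{proof}
Let $s(q,\Delta)$ be the Dedekind sum. Apply the signature theorem for group actions with isolated fixed points \cite{HZ} to $X_{U,n}\to X$. With Novikov additivity it gives
\begin{equation}\label{eq:signature}
\sigma(W_U)=|D|\,\bigl(\sigma(W)+4s(q,\Delta)\bigr)=\frac{m\,\delta}{3},
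\qquad m:=12\Delta\, s(q,\Delta)-3\Delta .
\end{equation}
For $\Delta=1$ we have $m=-3$, and we are done. Suppose that $\Delta>1$.

Unwrapped subgroups exist by Lemma~\ref{lem:unwrap}. The intersection form of $W_U$ has rank at most $\delta$, so $|m|\leq3$. A class of negative square in $W$ transfers to one in $W_U$, so $m\neq3$. We now rule out $|m|\leq2$.

We use the following facts from \cite[Chapter 4]{RG}. First, $m$ is an integer and $q(m-q)\equiv1\pmod\Delta$. So there is a matrix
\[
A=\begin{pmatrix}q&*\\ \Delta&m-q\end{pmatrix}\in SL_2(\Z).
\]
Second, Rademacher's function $\Psi$ is a conjugacy invariant on $PSL_2(\Z)$, and its value here is
\[
\Psi(A)=\frac m\Delta-12s(q,\Delta)-3\sign(m)=-3-3\sign(m).
\]
It equals $0$ on elements of order two, $\pm2$ on elements of order three, and $k$ on $\left(\begin{smallmatrix}1&k\\0&1\end{smallmatrix}\right)$. This excludes $m=0,\pm1,-2$. If $m=2$, then $A$ is conjugate to $\left(\begin{smallmatrix}1&-6\\0&1\end{smallmatrix}\right)$. It follows that $\Delta=6y^2$ for an integer $y$, and that $q\equiv1\pmod 6$.

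To exclude this last case, resolve the singular point of $X$. This inserts a negative definite linear plumbing, whose discriminant form is $\langle-q/\Delta\rangle$ on $\Z/\Delta$. By Novikov additivity, the rational Witt class of the resulting closed manifold is the sum of $\langle-\Delta\rangle$ and the class of the plumbing. Its intersection form is unimodular, so $\langle1/\Delta\rangle\oplus\langle q/\Delta\rangle$ vanishes in the Witt group of linking forms; see \cite[Chapter IV]{MH}. But $\Delta$ is exactly divisible by an odd power of $3$, and $q\equiv1\pmod3$. So the $3$-primary part of this form is twice a generator of the Witt group $\Z/4$ of $\F_3$. This is a contradiction.

Therefore $m=-3$. Now \eqref{eq:signature} gives the signature. Finally, $\Delta$ divides the odd number $q^2+3q+1$.
\end{proof}

In particular, the group $P$ of Lemma~\ref{lem:unwrap} has odd order.

\section{Correction terms and the definite covers}\label{sec:correction}

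In this section $U$ is an unwrapped subgroup. We abbreviate $W_U$, $Y_U$, $Y_U'$ and $X_{U,n}$ to $\wW$, $\wY$, $\wY'$ and $X_n$.

\subsection{The lattices of a block}
The intersection form of $\wW$ factors through $H_2(\wW;\Q)/H_2(\wY;\Q)$, which embeds in $H_2(\wW,\wY;\Q)=\Q^\delta$. By Proposition~\ref{prop:definite}, this embedding is onto and the form on it is negative definite. Hence the lifts of $K$ are rationally nullhomologous in $\wY$, and the radical of the form is the image of $H_2(\wY;\Q)$. Turning $\wW$ upside down gives the same statements for $\wY'$.

It follows that a class in $H^2(\wW)$ is torsion on $\wY$ if and only if it is torsion on $\wY'$. Let $\cH$ be the group of such classes, let $V=\cH\otimes\Q$, and let $x\colon\cH\to V$ be the natural map. Minus the cup product is a positive definite inner product $\langle\,,\rangle$ on the $\delta$-dimensional space $V$.

Put $L=H^2(\wW,\wY)$ and $L'=H^2(\wW,\wY')$. Since $\wW$ consists of $2$-handles attached along rationally nullhomologous curves, we have exact sequences
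\begin{equation}\label{eq:exact}
0\to L\to\cH\to\Tors H^2(\wY)\to0,\qquad
0\to L'\to\cH\to\Tors H^2(\wY')\to0 .
\end{equation}
Under Poincar\'e duality, the cocores of the handles form a basis of $L$ and the cores form a basis of $L'$. We orient them so that these two bases are dual to each other, and so that $D$ permutes each basis without signs. The map $x$ is injective on $L$ and $L'$, and we regard them as dual lattices in $V$.

Our only input from Floer theory is the following inequality. It concerns the twisted correction term $\ud(Z,\ft)\in\Q$. This is an invariant of the oriented diffeomorphism type of a closed three-manifold $Z$ with a torsion spin$^c$ structure $\ft$.

\begin{theorem}[Behrens--Golla {\cite[Theorem 4.1]{BG}}]
Let $(C,\fs)$ be a negative semidefinite spin$^c$ cobordism from $(Z,\ft)$ to $(Z',\ft')$. Suppose that $\ft$ and $\ft'$ are torsion and that $H_1(Z;\Q)\to H_1(C;\Q)$ is injective. Then
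\[
c_1(\fs)^2+b_2^-(C)\leq4\ud(Z',\ft')-4\ud(Z,\ft)+2b_1(Z')-2b_1(Z).
\]
\end{theorem}

For a spin$^c$ structure $\fs$ on $\wW$ with $c_1(\fs)\in\cH$, this reads
\begin{equation}\label{eq:dineq}
\delta-|x(c_1(\fs))|^2\leq4\ud(\wY',\fs|_{\wY'})-4\ud(\wY,\fs|_{\wY}).
\end{equation}

\subsection{The closed manifolds}
Consider the classes in $H^2(X_n)$ whose restriction to every block lies in $\cH$. Applying $x$ in each block sends them to the orthogonal sum $V^n$. Let $\Lambda_n\subset V^n$ be the image.

\begin{prop}\label{prop:diagonal}
The group $\Lambda_n$ is a lattice of rank $n\delta$ with an orthonormal basis.
\end{prop}

\begin{proof}
In the unimodular lattice $H^2(X_n)/\Tors$, let $I$ be the primitive sublattice rationally spanned by the duals of the surfaces in one copy of $\wY$. It is isotropic. A class lies in $I^\perp$ exactly when it is torsion on that copy of $\wY$, and then it is torsion on all the copies. The map $I^\perp\to V^n$ preserves the form up to sign, and it is rationally onto. Since $V^n$ is definite, its kernel is the radical $I$. So $\Lambda_n\cong I^\perp/I$ is unimodular of rank $n\delta$.

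A characteristic vector of $H^2(X_n)/\Tors$ pairs evenly with $I$. As $I$ is primitive, we can move it into $I^\perp$ by adding twice a vector. Adding elements of $2I^\perp$, we see that every characteristic vector $w$ of $\Lambda_n$ comes from a spin$^c$ structure on $X_n$ whose first Chern class lies in $\cH$ on each block.

Sum \eqref{eq:dineq} over the blocks. The right side cancels, leaving $|w|^2\geq n\delta$. By Elkies' theorem \cite{Elk}, a positive definite unimodular lattice in which every characteristic vector has square at least the rank is diagonal.
\end{proof}

\begin{lemma}\label{lem:ends}
Fix $\nu>0$. For all sufficiently large $n$, every non-zero vector $e=(e_j)\in\Lambda_n$ with $|e|^2\leq\nu$ satisfies one of the following.
\begin{enumerate}
\item[(i)] It has exactly one non-zero component, and this component lies in $L\cap L'$.
\item[(ii)] At least two of its non-zero components lie in $L\cup L'$.
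\end{enumerate}
\end{lemma}

\begin{proof}
Identify $\Tors H^2(\wY')$ with $T=\Tors H^2(\wY)$ using $\phi_U$. By \eqref{eq:exact}, a torsion class in $\cH$ is determined by its restriction to either end. Sending the incoming restriction to the outgoing one therefore defines an injection $\theta$ from a subgroup of $T$ into $T$.

The components $e_j$ lie in the lattice $x(\cH)$. So the number of non-zero components is bounded independently of $n$. For large $n$ we can find a maximal cyclic run of zero components of length at least $|T|$. Let $e_i$ be the non-zero component just before this run, and let $e_k$ be the one just after it.

Lift $e$ to a class $c\in H^2(X_n)$. On the blocks of the run, $c$ is torsion. Hence its restrictions to the successive copies of $\wY$ along the run form a sequence of $\theta$-iterates. This sequence has a repetition, and $\theta$ is injective, so all of its terms are periodic points of $\theta$.

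In particular, the first term is in the image of $\theta$. Thus, on the $i$th block, we may subtract a torsion class from $c$ so that it vanishes on the outgoing end. This shows that $e_i\in L'$. Likewise the last term is in the domain of $\theta$, and so $e_k\in L$. If $i=k$ we are in case (i), and otherwise we are in case (ii).
\end{proof}

\subsection{Summing over invariant spin$^c$ structures}
For the trivial group and a rational homology sphere, the summation in the next proof is due to Lee \cite{Lee}.

\begin{prop}\label{prop:average}
Let $Q\subset D$ be a subgroup with $\alpha(Q)=Q$. Suppose that $L^Q=(L')^Q$, and that this lattice has an orthogonal basis $f_1,\dots,f_k$ with $|f_i|^2=\delta/k$ for all $i$. Then every $Q$-invariant homomorphism $H_1(\wY)\to\Q/\Z$ vanishes on the lifts of $K$.
\end{prop}

\begin{proof}
Let $\cS(\wY)$ and $\cS(\wY')$ be the finite sets of torsion spin$^c$ structures whose isomorphism classes are fixed by $Q$. They are non-empty, since we can pull back spin structures from $Y$ and $Y'$. Because $\alpha(Q)=Q$, the map $\phi_U$ identifies them. Hence $\ud$ has the same sum over both sets.

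Let $\cS$ be the set of $Q$-invariant spin$^c$ structures on $\wW$ with $c_1\in\cH$. Since $L$ is a permutation module, $H^1(Q;L)=0$. By \eqref{eq:exact}, the restriction $\cS\to\cS(\wY)$ is onto, and its fibers are the orbits of $L^Q$. In the same way $\cS\to\cS(\wY')$ is onto, and its fibers are the orbits of $(L')^Q$.

For $\fs\in\cS$ write $x(c_1(\fs))=\sum_i y_i(\fs)f_i$ with $y_i(\fs)\in\Q$. The action of either $L^Q$ or $(L')^Q$ changes the vector $(y_i)$ by an arbitrary element of $2\Z^k$. Therefore the set
\[
\cS_0=\{\fs\in\cS\mid -1<y_i(\fs)\leq1\text{ for all }i\}
\]
maps bijectively to both $\cS(\wY)$ and $\cS(\wY')$. Summing \eqref{eq:dineq} over $\cS_0$ gives
\[
\frac\delta k\sum_{\fs\in\cS_0}\sum_{i=1}^k\bigl(1-y_i(\fs)^2\bigr)\leq0 .
\]
All the terms are non-negative, so they vanish. Thus $y_i(\fs)$ is an odd integer for every $\fs\in\cS$. Since $\cH^Q$ acts on $\cS$, we conclude that $x(\cH^Q)=L^Q$.

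Now let $\psi\colon H_1(\wY)\to\Q/\Z$ be $Q$-invariant. Its Bockstein is an invariant torsion class in $H^2(\wY)$. As $H^1(Q;L)=0$, it extends to a class in $\cH^Q$. After subtracting an element of $L^Q$, we may assume that the extension is torsion. It is then the Bockstein of a homomorphism $\psi_1\colon H_1(\wW)\to\Q/\Z$.

The lifts of $K$ bound in $\wW$, so $\psi_1$ vanishes on them. The difference $\psi-\psi_1|_{\wY}$ has zero Bockstein, so it lifts to a homomorphism to $\Q$. It also vanishes on the lifts of $K$, because they are torsion.
\end{proof}

\section{The intersection form in abelian covers}\label{sec:abelian}

We now verify the hypothesis of Proposition~\ref{prop:average} for the subgroups $U_N$ of Lemma~\ref{lem:unwrap}. A subscript $N$ refers to the cover associated with $U_N$, except that $G_N$ and $\pi_N$ keep their meaning. Thus $D_N/P=G_N$. Put
\[
\nu=|P|/\Delta,\qquad\text{so that}\qquad \delta_N=\nu\,|G_N| .
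\]
The reader who is interested only in $\Delta=1$ can take $P=1$ and $\nu=1$.

\begin{prop}\label{prop:standard}
For every sufficiently large multiple $N$ of $N_0$, we have $L_N^P=(L'_N)^P$. This lattice has an orthogonal basis of $|G_N|$ vectors of square $\nu$.
\end{prop}

\subsection{Vectors with small Fourier support}
The $P$-orbits of handles have size $\nu$, and $G_N$ permutes them simply transitively. Let $h\in L_N^P$ be the sum of the cocores in the orbit of the handle at the basepoint. Let $h'\in(L_N')^P$ be the sum of the corresponding cores. Then $h$ and $h'$ generate $L_N^P$ and $(L'_N)^P$ freely over $\Z[G_N]$, and
\begin{equation}\label{eq:dual}
\langle gh,g'h'\rangle=\begin{cases}\nu&\text{if }g=g',\\0&\text{otherwise,}\end{cases}\qquad g,g'\in G_N .
\end{equation}
Write $h=Rh'$ with $R\in\Q[G_N]$. By \eqref{eq:dual}, $R=\nu^{-1}\sum_g\langle h,gh\rangle g$. So $R(\chi)>0$ for every character $\chi$ of $G_N$, and for $u\in\Z[G_N]$ we have
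\begin{equation}\label{eq:parseval}
|uh|^2=\frac{\nu}{|G_N|}\sum_\chi|u(\chi)|^2R(\chi),\qquad
|uh'|^2=\frac{\nu}{|G_N|}\sum_\chi|u(\chi)|^2R(\chi)^{-1}.
\end{equation}
The \emph{Fourier support} of a vector in $V_N^P$ is the set of characters at which its isotypic component is non-zero.

The boundary torus of $M$ lifts to the $G$-cover of $M$. So $r$ and $r'$ define classes in the homology of $M$ with coefficients in any $\Z[G]$-module. Suppose that
\[
ar+br'=0\quad\text{in }H_1(M;\C[G_N]),\qquad a,b\in\C[G_N].
\]
Transfer a bounding chain to $M_{U_N}$ and cap it with meridian disks. The meridian disks for $r$ are the cocores, and those for $r'$ are the cores. We obtain a $2$-cycle in the interior of $W_{U_N}$. Computing its class relative to either end shows that, up to sign, its Poincar\'e dual is
\begin{equation}\label{eq:relation}
\Delta\,ah=\pm\Delta\,bh' .
\end{equation}
The cycle is integral if the relation is.

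\begin{lemma}\label{lem:minors}
\begin{enumerate}
\item[(a)] There are $a,b\in\Z[G]$ with $b\neq0$ such that $ar+br'=0$ in $H_1(M;\Z[G])$.
\item[(b)] There is a constant $C_1$, independent of $N$, such that
\[
C_1^{-|S|}\leq\prod_{\chi\in S}R(\chi)\leq C_1^{|S|}
\]
for every Galois-invariant set $S$ of characters of $G_N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a finite cell structure on $M$. Let $\partial$ be the matrix of the boundary map from $2$-chains to $1$-chains over $\Z[G]$, and regard $r$ and $r'$ as two further columns.

The lifts of $K$ are rationally nullhomologous in $Y_{U_N}$, and hence in the $G_N$-cover of $Y$. So, after evaluation at any character $\chi$ of $G_N$, the column $r'$ lies in the span of $r$ and the columns of $\partial$. Characters of finite order are Zariski dense. The same linear dependence therefore holds over the fraction field of $\Z[G]$. This proves (a).

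At a given $\chi$, Cramer's rule gives a relation $a_\chi(\chi)\,r+b_\chi(\chi)\,r'=0$ in twisted homology, with $b_\chi(\chi)\neq0$. Each of $a_\chi$ and $b_\chi$ is either zero or, up to sign, a minor of the matrix $(\partial\,|\,r\,|\,r')$. The same minors can be used throughout a Galois orbit.

By \eqref{eq:relation}, $|a_\chi(\chi)|\,R(\chi)=|b_\chi(\chi)|$. In particular $a_\chi(\chi)\neq0$. There are finitely many minors, so their values are bounded by a constant $C_1\geq1$. The product of the values of a minor over a Galois orbit is an integer, which is non-zero here. This proves (b).
\end{proof}

\begin{lemma}\label{lem:uncertainty}
Let $y$ be a non-zero vector in $L_N^P$ or $(L'_N)^P$, with Fourier support $S$. Then
\[
|y|^2\geq\frac{\nu\,|G_N|}{C_1\,|S|}.
\]
\end{lemma}

\begin{proof}
Write $y=uh$ or $y=uh'$ with $u\in\Z[G_N]$. Then $S=\{\chi\mid u(\chi)\neq0\}$, and this set is Galois-invariant. We first show that
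\begin{equation}\label{eq:product}
\prod_{\chi\in S}|u(\chi)|\geq\bigl(|G_N|/|S|\bigr)^{|S|}.
\end{equation}
Give $\R[G_N]$ the inner product in which the group elements are orthonormal. Let $J$ be the ideal generated by $u$, which has dimension $|S|$, and let $J_\Z=J\cap\Z[G_N]$. The dual lattice $J_\Z^*\subset J$ is the orthogonal projection of $\Z[G_N]$. It is generated by vectors of square $|S|/|G_N|$. By Hadamard's inequality, $\covol(J_\Z^*)^2\leq(|S|/|G_N|)^{|S|}$.

Multiplication by $u$ maps $J_\Z^*$ injectively into $J_\Z$. So the absolute value of its determinant is at least
\[
\covol(J_\Z)/\covol(J_\Z^*)=\covol(J_\Z^*)^{-2}.
\]
This proves \eqref{eq:product}.

Now apply the inequality of arithmetic and geometric means to \eqref{eq:parseval}. Together with \eqref{eq:product} and Lemma~\ref{lem:minors}(b), it gives
\[
|y|^2\geq\frac{\nu\,|S|}{|G_N|}\Bigl(\frac{|G_N|}{|S|}\Bigr)^2C_1^{-1}. \qedhere
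\]
\end{proof}

\subsection{The action on the diagonal basis}
We consider pairs $(N,n)$ such that $N_0\mid N$ and $\alpha^n$ is trivial on $D_N$. Divisibility makes them a directed set. Write $X_{N,n}$ for $X_{U_N,n}$ and $\Lambda_{N,n}$ for its lattice. The subgroup $P$ is normal in $D_N\rtimes\Z/n$, because $\pi_N$ is matched. The quotient
\[
\Gamma_{N,n}=G_N\rtimes\Z/n
\]
acts on $\Lambda_{N,n}^P$. It permutes the $P$-orbits of handles in $X_{N,n}$ simply transitively. Hence $\Lambda_{N,n}^P\otimes\Q$ is its regular representation.

\begin{lemma}\label{lem:free}
There is a vector $e\in\Lambda_{N,n}^P$ of square $\nu$ whose translates $\gamma e$, for $\gamma\in\Gamma_{N,n}$, form an orthogonal basis of $\Lambda_{N,n}^P$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:diagonal}, the group $D_N\rtimes\Z/n$ acts on an orthonormal basis of $\Lambda_{N,n}$ by signed permutations. Since $|P|$ is odd, no element of $P$ sends a unit vector to its negative. The sums over the $P$-orbits of unit vectors are therefore non-zero. Taken up to sign, they form an orthogonal basis of $\Lambda_{N,n}^P$, with $|\Gamma_{N,n}|$ elements.

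We claim that no $\gamma\neq1$ in $\Gamma_{N,n}$ fixes an orbit sum up to sign. We may assume that $\gamma$ has prime order. If the order is odd, then the trace of $\gamma$ counts the basis vectors that it fixes up to sign. This trace is zero, since the representation is regular.

Suppose that $\gamma$ has order two and fixes an orbit sum up to sign. Then some lift of $\gamma$ to $D_N\rtimes\Z/n$ fixes a unit vector $y$ up to sign. This lift has even order, so one of its powers is an involution $\iota$, and $\iota y=\pm y$. All point stabilizers in $X_{N,n}$ lie in $P$, so $\iota$ acts freely. Let $\rho$ be the quotient map by $\iota$, and let $c\in H^2(X_{N,n})$ be a lift of $y$. Then
\[
c^2+c\cdot\iota c=(\rho_!c)^2\equiv w_2\cdot\rho_!c=\rho^*w_2\cdot c\equiv c^2\pmod2 .
\]
So $c\cdot\iota c$ is even. But $c\cdot\iota c=\pm1$, and this contradiction proves the claim.

It follows that $\Gamma_{N,n}$ acts simply transitively on the orbit sums up to sign. All the orbits then have the same size, which is $n\delta_N/|\Gamma_{N,n}|=\nu$.
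\end{proof}

We call such a vector a \emph{generator}. The generators are exactly the vectors of square $\nu$ in $\Lambda_{N,n}^P$.

Suppose that $(N,n)$ divides $(N',n')$. Then $X_{N',n'}\to X_{N,n}$ is an unbranched regular cover. By Lemma~\ref{lem:unwrap}, its deck group $\Xi$ is identified with the kernel of $\Gamma_{N',n'}\to\Gamma_{N,n}$. Push-forward, defined through Poincar\'e duality, is an equivariant map $\Lambda_{N',n'}^P\to\Lambda_{N,n}^P$. The push-forward of a generator $e'$ has square
\[
\sum_{\xi\in\Xi}\langle e',\xi e'\rangle=\nu,
\]
so it is a generator. An inverse limit of non-empty finite sets is non-empty. Hence we can choose generators $e_{N,n}$ that are compatible under push-forward.

\subsection{Passing to the limit}

\begin{lemma}\label{lem:limit}
There are a constant $C_2$ and a compatible family of generators $e_{N,n}$ with the following property. In every block other than the $0$th, the component of $e_{N,n}$ has Fourier support of size at most $C_2|G_N|/N$.
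\end{lemma}

\begin{proof}
Let $a,b\in\Z[G]$ be as in Lemma~\ref{lem:minors}(a). Let $v_{N,n}$ be the vector with component $\Delta bh'$ in the $0$th block and zero in all other blocks. By \eqref{eq:relation}, it is dual to an integral cycle in the interior of the $0$th block. So it lies in $\Lambda_{N,n}^P$.

These vectors are compatible under push-forward, and they are non-zero for large $N$. By \eqref{eq:relation} and \eqref{eq:dual},
\[
|v_{N,n}|^2=\Delta^2\,|\langle ah,bh'\rangle|\leq\nu\Delta^2\|a\|_1\|b\|_1 ,
\]
where $\|\cdot\|_1$ is the sum of the absolute values of the coefficients.

Choose any compatible family of generators, and write
\[
v_{N,n}=c_{N,n}\,e_{N,n},\qquad c_{N,n}\in\Z[\Gamma_{N,n}].
\]
The $c_{N,n}$ are compatible under the quotient maps. Their coefficients are integers with bounded sum of squares, so $\|c_{N,n}\|_1$ is bounded. This norm does not decrease as we go up the tower, so it is eventually constant. From then on there is no cancellation under the quotient maps, and the size of the support also stabilizes. The supports then map bijectively to one another. Consequently the $c_{N,n}$ are the images of a single \emph{finite} sum
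\[
0\neq c\in\Z[\widehat\Gamma],\qquad \widehat\Gamma=\varprojlim\Gamma_{N,n}=\widehat G\rtimes\widehat\Z .
\]
Here $\widehat G$ and $\widehat\Z$ are profinite completions, and $\Z[\widehat\Gamma]$ is the ordinary group ring of the abstract group $\widehat\Gamma$.

Let a bar denote the involution $\gamma\mapsto\gamma^{-1}$ of a group ring. The coefficient of $\gamma$ in $c_{N,n}\bar c_{N,n}$ is $\nu^{-1}\langle v_{N,n},\gamma v_{N,n}\rangle$. This is zero if $\gamma$ moves the $0$th block. Therefore
\begin{equation}\label{eq:norm}
c\bar c\in\Z[\widehat G].
\end{equation}

The groups $\widehat G$ and $\widehat\Z$ are abelian and torsion-free. So $\Z[\widehat G]$ is a domain, and we can choose a translation-invariant total order on $\widehat\Z$. Write $c=\sum_\tau c_\tau\tau$, with $\tau\in\widehat\Z$ and $c_\tau\in\Z[\widehat G]$. Let $\tau_+$ and $\tau_-$ be the largest and smallest $\tau$ with $c_\tau\neq0$. The part of $c\bar c$ lying over $\tau_+\tau_-^{-1}$ is
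\[
c_{\tau_+}\,\tau_+\tau_-^{-1}\,\bar c_{\tau_-},
\]
which is not zero. By \eqref{eq:norm}, $\tau_+=\tau_-$. Replace each $e_{N,n}$ by $\tau_+e_{N,n}$. We may then assume that $c\in\Z[\widehat G]$.

Now fix $(N,n)$, let $e_j$ be the components of $e_{N,n}$, and let $u\in\Z[G_N]$ be the image of $c$. The equation $v_{N,n}=u\,e_{N,n}$ says that
\[
u\,e_0=\Delta bh',\qquad \alpha^j(u)\,e_j=0\quad\text{for }j\neq0 .
\]
By the first equation, every character that vanishes on $u$ also vanishes on $b$. By the second, the Fourier support of $e_j$ is contained in the zero set of $\alpha^j(u)$. So its size is at most the number of characters of $G_N$ that vanish on $b$. Since $b$ is a fixed non-zero Laurent polynomial, this number is at most $C_2|G_N|/N$, with $C_2$ depending only on $b$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:standard}]
Take $N>C_1C_2$, and then take $n$ so large that Lemma~\ref{lem:ends} applies. Let $e=e_{N,n}$ be the generator from Lemma~\ref{lem:limit}. Its components are $P$-invariant.

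In case (ii) of Lemma~\ref{lem:ends}, some non-zero component $e_j$ with $j\neq0$ lies in $L_N^P$ or $(L'_N)^P$. Lemmas~\ref{lem:uncertainty} and~\ref{lem:limit} then give
\[
|e_j|^2\geq\frac{\nu N}{C_1C_2}>\nu=|e|^2,
\]
which is impossible. So we are in case (i): the vector $e$ has a single non-zero component, which lies in $L_N^P\cap(L'_N)^P$.

The $G_N$-translates of this component are orthogonal and have square $\nu$. They span a lattice $E\subset L_N^P\cap(L'_N)^P$ of full rank. With respect to the form $\nu^{-1}\langle\,,\rangle$, the lattice $E$ is self-dual. By \eqref{eq:dual}, the lattices $L_N^P$ and $(L'_N)^P$ are dual to each other for the same form. Dualizing the inclusions $E\subset L_N^P$ and $E\subset(L'_N)^P$ shows that all three lattices are equal.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:invisible}]
The knot is rationally nullhomologous by Lemma~\ref{lem:homology}. We show that, under Assumption~\ref{ass}, there is no prime $p$ for which $\kappa^\Delta$ is $p$-visible. For $\Delta=1$ the assumption is vacuous, and we obtain (a). For $\Delta>1$ the conclusion contradicts the assumption, and we obtain (b).

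Suppose that $\kappa^\Delta$ survives in a finite $p$-quotient of $\pi_N$. After replacing $N$ by a multiple, we may assume that Proposition~\ref{prop:standard} holds for $N$. Define
\[
U^{(0)}=U_N,\qquad U^{(i+1)}=[\pi_N,U^{(i)}]\,(U^{(i)})^p .
\]
We prove by induction that every $U^{(i)}$ is unwrapped. This holds for $i=0$.

Assume that $U=U^{(i)}$ is unwrapped, and put $Q=\pi_N/U$. Since $\pi_N$ is matched, $\alpha(Q)=Q$. The map $W_U\to W_{U_N}$ is an unbranched cover, of degree $|Q|/|P|$. Pullback sends the sum of a $P$-orbit of cores or cocores to the sum of a $Q$-orbit, and it multiplies inner products by the degree. So Proposition~\ref{prop:standard} shows that in $W_U$ we have $L^Q=(L')^Q$, with an orthogonal basis of $|G_N|$ vectors of square
\[
\nu\,|Q|/|P|=|Q|/\Delta=\delta/|G_N| .
\]
Thus Proposition~\ref{prop:average} applies.

A lift of $K$ represents $\kappa^\Delta\in U=\pi_1(Y_U)$. Every homomorphism $U/U^{(i+1)}\to\Z/p$ is invariant under conjugation by $\pi_N$, and so it kills $\kappa^\Delta$. Since $U/U^{(i+1)}$ is an elementary abelian $p$-group, we get $\kappa^\Delta\in U^{(i+1)}$. By Lemma~\ref{lem:next}, $U^{(i+1)}$ is matched. It is unwrapped because it is contained in $U_N$. This completes the induction.

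Finally, $U^{(i)}$ is contained in the corresponding term of the lower $p$-central series of $\pi_N$. So every homomorphism from $\pi_N$ to a finite $p$-group kills some $U^{(i)}$, and hence kills $\kappa^\Delta$. This is a contradiction.
\end{proof}

We prove Theorem~\ref{thm:main} for a larger class of manifolds. Say that $Y$ has \emph{property} (R) if, for every prime $p$, some $\pi_N$ is residually a finite $p$-group.

\begin{theorem}\label{thm:R}
Suppose that $Y$ has property \textup{(R)}. If a knot in $Y$ has a non-trivial surgery $Y'$ with $Y'\cong Y$, then the knot is trivial.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:invisible}, $\kappa^\Delta$ is rationally nullhomologous and fails to be $p$-visible for some $p$. Property (R) then gives $\kappa^\Delta=1$.

An element of finite order lies in every $\pi_N$. By property (R), its order is a power of $p$ for every prime $p$, so the element is trivial. Thus $\kappa=1$, and Theorem~\ref{thm:DMR} applies.
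\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We recall the standard reason why these manifolds have property (R). Suppose that $Y$ is fibered, so that $\pi=F\rtimes_\psi\Z$, where $F$ is the fundamental group of a closed oriented surface. Fix $p$, and choose $N$ such that $\psi^N$ acts trivially on $H_1(F;\F_p)$.

The group $F$ is residually a finite $p$-group \cite{Bau}. So its characteristic finite $p$-quotients $F/F_0$ separate its elements. On each of them $\psi^N$ acts trivially modulo the Frattini subgroup, and therefore has $p$-power order. Thus $F\rtimes N\Z$ maps onto the $p$-groups $(F/F_0)\rtimes\Z/p^k$ for all large $k$. These maps separate its elements. Hence $F\rtimes N\Z$ is residually a finite $p$-group, and so is its subgroup $\pi_N$.

For a connected sum, choose one $N$ that works for all the summands. By the Kurosh subgroup theorem, $\pi_N$ is a free product of a free group and of copies of the corresponding subgroups for the summands. It is residually a finite $p$-group by Gruenberg's theorem on free products \cite{Gru}. Now apply Theorem~\ref{thm:R}.
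\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complement}]
Let $f$ be an orientation-preserving homeomorphism between the exteriors. If $f$ takes meridian to meridian, then it extends to a homeomorphism of $Y$ carrying one knot to the other. Otherwise each of the two knots has a non-trivial surgery that returns $Y$. By Theorem~\ref{thm:main} both knots are trivial, and so they are isotopic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:twist}]
Any two of these mapping tori are related by a non-trivial surgery on a copy of $c$ in a fiber. This knot is not nullhomotopic, since the fiber is $\pi_1$-injective. Apply Theorem~\ref{thm:main}.
\end{proof}

\section{Two examples illustrating the hypotheses}\label{sec:examples}

\begin{example}
Theorem~\ref{thm:main} is false for orientation-reversing homeomorphisms. Reversing the direction of the circle identifies the mapping torus of $T_c$ with that of $T_c^{-1}$, and these manifolds are related by a surgery on $c$. The proof breaks down at Proposition~\ref{prop:definite}, because the closed-up space $X$ is not orientable.
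\end{example}

\begin{example}
It also matters that there is only one knot. Let $Y$ be the $0$-surgery on the figure-eight knot, which is a torus bundle. The figure-eight knot can be unknotted by a crossing change of either sign. So $Y$ contains nullhomologous knots $c_+$ and $c_-$ such that $\pm1$-surgery on $c_\pm$ gives $S^1\times S^2$. Neither knot is nullhomotopic, since killing either one makes $\pi_1(Y)$ cyclic.

Compose the trace of the surgery on $c_-$ with the reversed trace of the surgery on $c_+$. This is a negative definite cobordism
\[
Y\longrightarrow S^1\times S^2\longrightarrow Y
\]
made of two $2$-handles, whose first attaching circle is homotopically essential. So definiteness and correction terms alone cannot prove Theorem~\ref{thm:main}.

The step that fails is Lemma~\ref{lem:limit}. In the infinite cyclic cover, the second handle carries a class whose equivariant square is, up to sign, the Alexander polynomial
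\[
3-t-t^{-1}=1+(1-t)(1-t^{-1}).
\]
With two orbits of basis vectors, the single product $c\bar c$ in \eqref{eq:norm} is replaced by a sum of two such products, as in this identity. The extreme terms of a sum can cancel, and so the basis vectors need not be confined to one handle.
\end{example}

\begin{thebibliography}{DLME}

\bibitem[Bau]{Bau} G. Baumslag, \emph{On generalised free products}, Math. Z. \textbf{78} (1962), 423--438.

\bibitem[BG]{BG} S. Behrens and M. Golla, \emph{Heegaard Floer correction terms, with a twist}, Quantum Topol. \textbf{9} (2018), 1--37.

\bibitem[CY]{CY} T. Cremaschi and A. Yarmola, \emph{Knots in circle bundles are determined by their complements}, preprint, 2024.

\bibitem[DLME]{DLME} A. Daemi, T. Lidman and M. Miller Eismeier, \emph{Filtered instanton homology and cosmetic surgery}, arXiv:2410.21248.

\bibitem[DMR]{DMR} A. Daemi, C. Manolescu and N. Rozenblyum, \emph{Nullhomotopic knots are determined by their complements}, arXiv:2511.05472.

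\bibitem[Elk]{Elk} N. D. Elkies, \emph{A characterization of the $\Z^n$ lattice}, Math. Res. Lett. \textbf{2} (1995), 321--326.

\bibitem[EK]{EK} H. Endo and D. Kotschick, \emph{Bounded cohomology and non-uniform perfection of mapping class groups}, Invent. Math. \textbf{144} (2001), 169--175.

\bibitem[FHMT]{FHMT} S. Friedl, I. Hambleton, P. Melvin and P. Teichner, \emph{Non-smoothable four-manifolds with infinite cyclic fundamental group}, Int. Math. Res. Not. (2007).

\bibitem[FPS]{FPS} D. Futer, J. S. Purcell and S. Schleimer, \emph{Excluding cosmetic surgeries on hyperbolic 3-manifolds}, arXiv:2403.10448.

\bibitem[Gai]{Gai} F. Gainullin, \emph{Heegaard Floer homology and knots determined by their complements}, Algebr. Geom. Topol. \textbf{18} (2018), 69--109.

\bibitem[Gor]{Gor} C. McA. Gordon, \emph{Dehn surgery on knots}, Proceedings of the International Congress of Mathematicians (Kyoto, 1990), 631--642.

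\bibitem[GL]{GL} C. McA. Gordon and J. Luecke, \emph{Knots are determined by their complements}, J. Amer. Math. Soc. \textbf{2} (1989), 371--415.

\bibitem[Gru]{Gru} K. W. Gruenberg, \emph{Residual properties of infinite soluble groups}, Proc. London Math. Soc. (3) \textbf{7} (1957), 29--62.

\bibitem[HR]{HR} I. Hambleton and C. Riehm, \emph{Splitting of Hermitian forms over group rings}, Invent. Math. \textbf{45} (1978), 19--33.

\bibitem[Han]{Han} J. Hanselman, \emph{Heegaard Floer homology and cosmetic surgeries in $S^3$}, J. Eur. Math. Soc. \textbf{25} (2023), 1627--1670.

\bibitem[HZ]{HZ} F. Hirzebruch and D. Zagier, \emph{The Atiyah--Singer theorem and elementary number theory}, Publish or Perish, 1974.

\bibitem[Kir]{Kir} R. Kirby (ed.), \emph{Problems in low-dimensional topology}, Geometric Topology (Athens, GA, 1993), Amer. Math. Soc., 1997.

\bibitem[KO]{KO} M. Korkmaz and B. Ozbagci, \emph{Minimal number of singular fibers in a Lefschetz fibration}, Proc. Amer. Math. Soc. \textbf{129} (2001), 1545--1549.

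\bibitem[Lac]{Lac} M. Lackenby, \emph{Dehn surgery on knots in 3-manifolds}, J. Amer. Math. Soc. \textbf{10} (1997), 835--864.

\bibitem[Lee]{Lee} S.-J. Lee, \emph{Cosmetic crossings and the knot complement problem}, arXiv:2611.24532.

\bibitem[MH]{MH} J. Milnor and D. Husemoller, \emph{Symmetric bilinear forms}, Springer, 1973.

\bibitem[NW]{NW} Y. Ni and Z. Wu, \emph{Cosmetic surgeries on knots in $S^3$}, J. Reine Angew. Math. \textbf{706} (2015), 1--17.

\bibitem[OAI]{OAI} OpenAI, \emph{Purely cosmetic surgery on knots in the three-sphere}, preprint, 2026, github.com/openai/math.

\bibitem[RG]{RG} H. Rademacher and E. Grosswald, \emph{Dedekind sums}, Carus Mathematical Monographs 16, Math. Assoc. America, 1972.

\end{thebibliography}
\end{document}
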